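\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\wh}{\widehat}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Tails of the defect and crystallization]{Tail asymptotics for the defect of Berry's random wave and a crystallization transition}
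\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The defect of Berry's planar random wave on a domain of size $t$ is the area where the wave is positive minus the area where it is negative. We find the logarithmic asymptotics of its tails, with exact constants, at all scales between the standard deviation $t$ and the area $t^2$. The tails are Gaussian up to an explicit multiple of $t^{5/4}$, where a first-order transition occurs. Beyond it, the conditioned wave contains a hexagonal pattern that is coherent across the domain, and the tail exponent crosses over from $2$ to $2/3$. The results hold for integrals of any odd function of bounded variation with nonzero third Hermite coefficient. The proof combines a Stein expansion along the F\"ollmer process with a null-form estimate for odd functions of solutions of the Helmholtz equation.
\end{abstract}

\maketitle
\tableofcontents

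\section{Introduction}

Let $B=\{B_x\}_{x\in\R^2}$ be Berry's random wave \cite{Ber}, the centered stationary Gaussian field with covariance $J(x)=J_0(|x|)$. Fix a compact convex set $D\subset\R^2$ with nonempty interior, and consider
\[
Y_t=\int_{tD}\varphi(B_x)\,dx,\qquad \varphi=\sum_{q\ge0}a_qH_q ,
\]
where the $H_q$ are the Hermite polynomials. The main example is $\varphi=\sgn$. Then $Y_t$ is called the \emph{defect}, and it is an affine function of the area of $\{B>0\}\cap tD$. We ask how unlikely a given defect is, and what the wave looks like when it occurs.

\smallskip\noindent
$\bullet$ {\bf Notations.} We write $f\les g$ for $f\le Cg$, $f\asymp g$ for $f\les g\les f$, $f\ll g$ for $f/g\to0$, and $f\sim g$ for $f/g\to1$. Limits are taken as $t\to\infty$, possibly along a sequence. We let $N$ be a standard normal variable, $P_\tau\varphi(z)=\E\varphi(z+\sqrt\tau N)$, and $\wh g(\xi)=\int e^{-i\xi\cdot x}g(x)dx$.

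\subsection{Central limit theorems}
The variance of $Y_t$ has order $t^3$ if $a_2\neq0$, and order $t^2$ for the defect \cite{GMT}. Asymptotic normality follows in most cases from the Breuer--Major theorem \cite{BM} or from the spectral theorem of Maini and Nourdin \cite{MN}. Maini, Rossi and Zheng \cite{MRZ} proved quantitative and almost sure central limit theorems with no regularity assumption on $\varphi$. The planar defect is among the cases they list as open. The missing central limit theorem for the third chaos has since been proved by Grotto \cite{Gro}. For the defect of random spherical harmonics, see \cite{MW}.

\subsection{Beyond the standard deviation}
Much less is known about tails. Macci, Rossi and Todino \cite{MRT} obtained moderate deviations for the nodal length of random spherical harmonics in a narrow range, by reduction to one Wiener chaos. Muirhead and Wigman \cite{MuW} studied the probability that the defect is a fixed small fraction of the area. For random spherical harmonics on a mesoscopic cap of $\mathbb S^2$ with a radius of $t$ wavelengths, they bound it above by $e^{-ct}$ and below by $e^{-Ct^2}$.

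The chaos expansion is poorly suited to this question. Every odd chaos of order $q\ge3$ contributes to the limiting variance of the defect, while for large $q$ the $q$-th chaos has far heavier tails than the defect itself.

\subsection{Main results}

\begin{condition}\label{cond}
The function $\varphi$ is odd, has bounded variation on $\R$, and $a_3\ne0$.
\end{condition}

Let $p_1$ be the uniform probability measure on the unit circle and let $p_q=p_1^{*q}$, identified with its density when $q\ge2$. The limit of $\Var(Y_t)/t^2$, apart from the first chaos, is
\[
\sigma^2=4\pi^2\Vol(D)\sum_{q\ge3\text{ odd}}q!\,a_q^2\,p_q(0)\in(0,\infty).
\]
A \emph{triad} is a triple of unit vectors with $\theta_1+\theta_2+\theta_3=0$. Set
\[
K_D=\sup\Big|\int_D\prod_{k=1}^3A_k(x\cdot\theta_k^\perp)\,dx\Big|,\qquad \kappa=\sqrt{2/3}\;|a_3|\,K_D ,
\]
where the supremum runs over triads and unit vectors $A_k\in L^2(\R;\mathbb C)$. By Cauchy--Schwarz, $0<K_D<\infty$. Finally, define
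\begin{equation}\label{It}
I_t(y)=\min_{a\ge0}\Big\{\frac{a^2}2+\frac{(y-\kappa\sqrt t\,a^3)_+^2}{2\sigma^2t^2}\Big\},
\qquad z_c=\frac{2\,\sigma^{3/2}}{3^{3/4}\kappa^{1/2}} .
\end{equation}

\begin{theorem}[Tails]\label{thm1}
Assume Condition \ref{cond} and let $t\ll y\ll t^2$. Then
\[
-\log\PP(Y_t\ge y)\sim I_t(y).
\]
In particular,
\[
-\log\PP(Y_t\ge y)\sim
\begin{cases}
\dfrac{y^2}{2\sigma^2t^2}&\text{if } t\ll y\le z_ct^{5/4},\\[3mm]
\dfrac12\Big(\dfrac{y}{\kappa\sqrt t}\Big)^{2/3}&\text{if } t^{5/4}\ll y\ll t^2 .
\end{cases}
\]
\end{theorem}

The minimizer in \eqref{It} jumps away from zero at $y=z_ct^{5/4}$. The next theorem identifies it as the size of a hexagonal pattern.

\begin{theorem}[Crystallization]\label{thm2}
Assume Condition \ref{cond}, $y\ll t^2$ and $\liminf y/t^{5/4}>z_c$. Let $a^*$ be the minimizer in \eqref{It}, and put $\rho=a^*/\sqrt{6t}$. Fix $\eta>0$ and finitely many functions $\psi\in L^2(D)$. Conditionally on $\{Y_t\ge y\}$, with probability tending to one, there are a triad and unit vectors $A_k\in L^2(\R;\mathbb C)$ such that
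\begin{equation}\label{ext}
\sgn(a_3)\re\int_D\prod_{k=1}^3A_k(x\cdot\theta_k^\perp)\,dx>K_D-\eta
\end{equation}
and, for each of the given $\psi$,
\[
\sup_{|\theta|=1}\Big|\int_D\psi(x)e^{-it\theta\cdot x}\Big(\frac{B_{tx}}{\rho}-2\re\sum_{k=1}^3A_k(x\cdot\theta_k^\perp)e^{it\theta_k\cdot x}\Big)dx\Big|<\eta .
\]
\end{theorem}

\begin{corollary}[Macroscopic sign imbalance]\label{cor}
For $\varphi=\sgn$,
\[
\lim_{v\downarrow0}\ \limsup_{t\to\infty}\Big|\frac{-\log\PP(Y_t\ge vt^2)}{v^{2/3}\,t}-\frac32\Big(\frac{\pi}{K_D^2}\Big)^{1/3}\Big|=0 .
\]
\end{corollary}

Thus, in the planar model, the correct speed is the one in the upper bound of \cite{MuW}. At nonzero levels the excursion area has $a_2\ne0$. The following much easier statement shows that it has no transition below the scale $t^2$.

\begin{proposition}\label{prop2}
If $\varphi$ is bounded and measurable, $a_2\neq0$ and $t^{3/2}\ll y\ll t^2$, then $-\log\PP(Y_t-\E Y_t\ge y)\sim y^2/(2\Var Y_t)$.
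\end{proposition}

\subsection{Further comments}

\begin{remark}[On the exponents]
The third chaos of $Y_t$ resembles $\sqrt t$ times a sum of about $t$ independent products of three Gaussians, one for each distinguishable triad. Formula \eqref{It} has the shape found by Nagaev \cite{Nag} for independent variables with stretched exponential tails. That a cubic term selects hexagons is familiar from Landau theory \cite{AM}. The work lies in showing that the other chaoses together offer no cheaper strategy, although each one of high order does. We make no claim about the exact rate when $y$ is a fixed fraction of $t^2$, or about higher dimensions.
\end{remark}

\begin{remark}[On the method]
We represent the conditioned law by its F\"ollmer process \cite{Fol,Leh}. The use of this process to extract a mean-field part in nonlinear large deviations is due to Eldan \cite{El1,El2}; see also \cite{EM}. The estimate \eqref{null} below rests on the classical bilinear restriction argument \cite{Fef}, applied to a null form in the spirit of \cite{KM}. Two steps are specific to this paper. Lemma \ref{lem:odd} reduces an odd function of an arbitrary wave to its cubic term, even where the wave is large. Proposition \ref{prop:stein} controls the error of the mean-field approximation down to the Gaussian scale, uniformly enough in the frequency to reach discontinuous $\varphi$.
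\end{remark}

\noindent
$\bullet$ {\bf Organization.} Section \ref{S2} sets up the tools. The main results are proved in Section \ref{S3}, using five lemmas whose proofs are in Section \ref{S4}.

\section{Preliminaries}\label{S2}

From now on $1\ll s\ll t$ is the speed, and
\[
\Sigma=t\sqrt s+\sqrt t\,s^{3/2}
\]
is the matching size of deviation. We often use that $\Sigma\ge t^{3/4}s$ and that $t+s^2=o(\Sigma)$.

\subsection{Waves and Fourier weights}
Let $\fH$ be the Hilbert space of real functions $h(x)=\int e^{i\theta\cdot x}\tilde h(\theta)p_1(d\theta)$, with norm $\|h\|=\|\tilde h\|_{L^2(p_1)}$. With $e_x=J(\cdot-x)$ we have $h(x)=\langle h,e_x\rangle$, and $B$ is an isonormal process over $\fH$ evaluated at the $e_x$. For operators and tensors, $\|\cdot\|$ is the Hilbert--Schmidt norm. The symbol $\nabla$ denotes the gradient in $\fH$.

One has $p_2(\xi)=(\pi^2|\xi|\sqrt{4-|\xi|^2})^{-1}$ for $|\xi|<2$. The density $p_3$ is continuous and positive at $0$, and is bounded outside any neighbourhood of the unit circle \cite{BSWZ}. For $q\ge5$, $\sup p_q\les\int|J|^q\les1/q$ by \cite[Lemma 1.10]{MRZ}.

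\begin{lemma}\label{lem:schur}
Suppose that $\mu$ gives mass at most $KL^{-2}$ to every disc of radius $1/L$. Let $v(x)=(1+|x-x_0|/L)^{-3}$. Then
\[
\int v(x)\Big|\int e^{i\xi\cdot x}c(\xi)\,d\mu\Big|^2dx\les K\int|c|^2d\mu,
\qquad \int|\wh g|^2d\mu\les K\int\frac{|g|^2}v .
\]
\end{lemma}

\begin{proof}
Majorize the indicator of a square of side $L$ by a function with Fourier support in a disc of radius $1/L$, apply Schur's test, and sum over squares. This gives the first bound. The second is its dual.
\end{proof}

For $\mu=p_1$ one may take $K\asymp L$. Define
\[
\omega(x)=(1+|x|/t)^{-3},\qquad \|g\|_\omega^2=\int\omega|g|^2,\qquad
m(\xi)=\frac{|\xi|^{-1}+\big||\xi|-2\big|^{-1/2}}{(1+|\xi|)^4}.
\]
Then $m$ is integrable and $p_2\les m$. With $L=t$, the admissible orders of $K$ are
\begin{equation}\label{table}
\begin{cases}
t&\text{for } p_1,\ p_2,\ m,\\
\sqrt t&\text{for } m\mathbf 1_{\{|\xi|>1\}},\\
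\log t&\text{for } (1+|\xi|^2)(m*p_1),\ (1+|\xi|^2)(m*p_2),\text{ and } p_q \text{ with } q\ge3 .
\end{cases}
\end{equation}
Indeed, the average of $m$ at scale $1/t$ is $\les m_t$, where $m_t\le m$ is obtained by adding $1/t$ to $|\xi|$ and to $||\xi|-2|$ in the numerator of $m$. Also $m_t*p_1\les(1+|\xi|)^{-4}\log t$, since circles of radii $1$ and $2$ have at most simple tangency. In particular,
\begin{equation}\label{frame}
\|h\|_\omega\les\sqrt t\,\|h\|,\qquad h\in\fH .
\end{equation}

Fix a real even Schwartz function $\chi$ such that $\wh\chi=1$ near $0$ and $\wh\chi(\xi)=0$ for $|\xi|\ge1/10$. Put
\[
w=\mathbf 1_{tD}*\chi,\qquad \cY(g)=\int w\,\varphi(g(x))\,dx,\qquad \cY_r(g)=\int w\,P_{1-r}\varphi(g(x))\,dx .
\]
Since $\|w-\mathbf 1_{tD}\|_1\les t$, we have $Y_t=\cY(B)+O(t)$ surely. It therefore suffices to study $\cY(B)$. The function $w$ and its first derivatives are $O(\omega)$, and $\int wh=0$ for $h\in\fH$.

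Let $\|g\|_*^2=\int|\wh{wg}|^2m$. For $|g|\le1$ and $|\xi_0|\le1$,
\begin{equation}\label{temp}
\int|\wh{wg}(\xi+\xi_0)|^2p_2(\xi)\,d\xi\les(1+t|\xi_0|)\|g\|_*^2+t^{-100}.
\end{equation}
To see this, multiply $wg$ by a smooth cutoff at scale $t$ that equals one on a $t$-neighbourhood of $tD$. This changes $wg$ by less than any power of $t$ in $L^1$. It allows us to replace $p_2$ by its average at scale $1/t$, and $m_t(\cdot-\xi_0)\les(1+t|\xi_0|)m_t$.

For $g=\sum g_qH_q$ we have $\E|\wh{wg(B)}|^2=\sum q!g_q^2n_q$, where $n_q=|\wh w|^2*p_q$. Let $\mathbb A=\{1/2\le|\xi|\le3/2\}$. The bounds on $p_q$ give, for odd $q$,
\begin{equation}\label{nq}
\int n_q\les t^2,\qquad n_q\les t^2/q\ \text{ outside }\mathbb A,\qquad \int m\,n_q\les t^2/q .
\end{equation}
Moreover $n_1(0)=0$, and $n_q(0)/t^2\to4\pi^2\Vol(D)p_q(0)$ for odd $q\ge3$. Hence $\Var\cY(B)\sim\sigma^2t^2$ under Condition \ref{cond}.

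\subsection{Basics on the F\"ollmer process}
Call a probability density $f$ with respect to the law of $B$ \emph{admissible} if it is a smooth function of finitely many Gaussian coordinates, has bounded derivatives, and satisfies $0<\inf f\le\sup f\le e^s$. The conditional law given an event of probability at least $2e^{-s}$ is a total variation limit of such laws. All estimates below, including the $o(\cdot)$ terms, are uniform over admissible $f$.

Let $(W_r)_{r\in[0,1]}$ be a cylindrical Brownian motion on $\fH$ with filtration $(\cF_r)$, so that the field $W_1$ has the law of $B$. Put $f_r=\E f(\cdot+W_{1-r})$ and
\[
dX_r=u_r\,dr+dW_r,\quad u_r=\nabla\log f_r(X_r),\quad A_r=\nabla^2\log f_r(X_r),\quad S_r=s-\log f_r(X_r),
\]
with $X_0=0$. We use three standard facts \cite{Fol,Leh}.

\smallskip
{\bf (F1)} The law of $X_r$ has density $f_r\le e^s$ with respect to that of $W_r$. Hence $\PP(S_r>s+v)\le e^{-v}$. The process $Z_r=X_r-rX_1$ is a Brownian bridge independent of $X_1$.

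{\bf (F2)} One has $du_r=A_rdW_r$. By It\^o's formula for $\log f_r(X_r)$,
\[
(1-r_0)\|u_{r_0}\|^2+\E\Big[\int_{r_0}^1(1-r)\|A_r\|^2dr\,\Big|\,\cF_{r_0}\Big]=\E\Big[\int_{r_0}^1\|u_r\|^2dr\,\Big|\,\cF_{r_0}\Big]\le2S_{r_0}.
\]

{\bf (F3)} Put $\eps=1-r$. Given $\cF_r$, the vector $(X_1-X_r)/\sqrt\eps$ has mean $\sqrt\eps\,u_r$, covariance $\mathrm{Id}+\eps A_r$, and relative entropy at most $S_r$. Gaussian laws minimize relative entropy for given first two moments. So the eigenvalues $l_i>-1$ of $\eps A_r$ satisfy
\[
\eps\|u_r\|^2+\sum_i\big(l_i-\log(1+l_i)\big)\le2S_r .
\]
In particular, $\eps A_r$ is the sum of an operator of Hilbert--Schmidt norm $O(\sqrt{S_r})$ and one of trace norm $O(S_r)$.

\smallskip
Write $\fn_r^2=(1-r)^2\E\|A_r\|^2$. Taking $r_0=0$ in (F2) gives
\begin{equation}\label{budget}
\int_0^1\fn_r^2\,\frac{dr}{1-r}\le2s,\qquad \E\|X_r-W_r\|^2\le2s .
\end{equation}
From (F1) and (F3) we also obtain
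\begin{equation}\label{bridge}
u_r=X_1+\frac{Z_r}r-\frac{\E[Z_r|\cF_r]}{r(1-r)} .
\end{equation}
For any adapted drift $v$, the law of $W_1+\int_0^1v_rdr$ has relative entropy at most $\frac12\E\int_0^1\|v_r\|^2dr$, with equality for $v=u$ \cite{Leh}.

The next lemma is the geometric Brascamp--Lieb inequality, with the proof of \cite{Leh}.

\begin{lemma}\label{lem:BL}
Let $v_x\in\fH$ be unit vectors and let $\varpi\ge0$ be integrable, with $\int\varpi(x)\langle h,v_x\rangle^2dx\le\|h\|^2$ for all $h$. For bounded measurable $g$,
\[
\log\E\exp\int\varpi(x)\,g(x,\langle B,v_x\rangle)\,dx\le\int\varpi(x)\log\E e^{g(x,N)}dx .
\]
Under a law with density at most $e^s$, the mean of the first integral is therefore at most $s$ plus the right-hand side.
\end{lemma}

\begin{proof}
For any smooth tilt, the relative entropy of $\langle X_1,v_x\rangle$ is at most $\frac12\E\int\langle u_r,v_x\rangle^2dr$. Its integral against $\varpi$ is thus at most the relative entropy of $X_1$. The Gibbs variational principle gives both assertions.
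\end{proof}

\subsection{Auxiliary results on deterministic waves}
Put $T(h)=\int wh^3$. The next two lemmas are proved in Section \ref{S4}.

\begin{lemma}\label{lem:odd}
For $h\in\fH$ we have $\|\chi*h^3\|_{4/3}\les\|h\|^3$, and
\[
\Big|\int w\sin h\Big|\les\sqrt t\,\|h\|^3,\qquad
\Big|\int w\sin h+\frac{T(h)}6\Big|\les\|h\|^4,\qquad
\|\sin h\|_*\les\|h\|^3+\sqrt t\,\|h\| .
\]
\end{lemma}

\begin{lemma}\label{lem:cubic}
We have $\sup_{\|h\|=1}a_3T(h)\sim\kappa\sqrt t$. For every $\eta>0$ there is $\eta'>0$ such that the following statements hold for large $t$.

{\rm(i)} Some unit vector $h_0$ satisfies $a_3T(h_0)\ge(\kappa-\eta)\sqrt t$ and $\sup|h_0|\les_\eta t^{-1/2}$.

{\rm(ii)} If $\|h\|=1$ and $a_3T(h)\ge(\kappa-\eta')\sqrt t$, then there are a triad and unit vectors $A_k$ satisfying \eqref{ext} and
\[
\Big\|\sqrt{6t}\,h(tx)-2\re\sum_kA_k(x\cdot\theta_k^\perp)e^{it\theta_k\cdot x}\Big\|_{L^2(D)}<\eta .
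\]

{\rm(iii)} There is a linear map $M$ from fields to operators on $\fH$ such that
\[
|T(h)-T(h')|\le\|M(h-h')\|_\op(\|h\|+\|h'\|)^2+\eta\sqrt t\,(\|h\|+\|h'\|)^3 ,
\]
with $\|M(h)\|_\op\les_\eta t^{1/4}\|\tilde h\|_{L^4(p_1)}$ and $\E\|M(B)\|_\op^8\les_\eta t^5$.
\end{lemma}

\section{Main proofs}\label{S3}

\subsection{A Stein expansion under the tilted law}\label{S31}
We first study the function $\sin(\lambda\,\cdot)$. Let $\lambda>0$ and $r=1-\eps$ satisfy
\begin{equation}\label{range}
r\ge c_0,\qquad c_0\le\eps(1+\lambda)^2\le1/c_0 .
\end{equation}
Constants in this subsection may depend on $c_0>0$. We drop the index $r$ from $X,u,A,\fn$, and set $F(x)=\langle Ae_x,e_x\rangle$.

View $A$ as a kernel on pairs $(\theta,\theta')$ and condition on $\theta+\theta'$. This gives $F(x)=\int e^{i\xi\cdot x}c\,p_2\,d\xi$ with $\int|c|^2p_2\le\|A\|^2$. For a symmetric Borel set $U$, let $F^U$ be the part of this integral over $U$.

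The divergence for the law of $X$ is $\delta(v)=\langle X/r-u,v\rangle-\operatorname{tr}\nabla v$. It has mean zero. Integration by parts and the bound $A\ge-1/\eps$ give
\begin{equation}\label{iso}
\E\,\delta(v)^2=\E\langle(r^{-1}-A)v,v\rangle+\E\operatorname{tr}(\nabla v)^2\les\eps^{-1}\E\|v\|^2+\E\|\nabla v\|^2 .
\end{equation}
For $0\le\alpha\le\lambda$ put $\beta=\lambda-\alpha$ and
\[
\Theta_\alpha=\alpha X+\beta ru,\quad k_\alpha=e^{-r(\lambda^2-\alpha^2)/2},\quad g_\alpha=k_\alpha\sin\Theta_\alpha,\quad \delta_\alpha(x)=\delta\big(\cos\Theta_\alpha(x)\,e_x\big).
\]
The derivative of $\Theta_\alpha(x)$ in the direction $e_x$ is $\alpha+\beta rF(x)$. Therefore
\begin{equation}\label{ode}
\partial_\alpha g_\alpha=rk_\alpha\delta_\alpha-r^2\beta Fg_\alpha .
\end{equation}
Let $G_j=\int_0^\lambda\frac{\beta^j}{j!}g_\alpha\,d\alpha$. Integrating \eqref{ode} and using (F1), we get
\begin{equation}\label{main}
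e^{-r\eps\lambda^2/2}\,\E\int w\sin(r\lambda X_1)=\E\int w\sin(\lambda X)=\E\int wg_0-r^2\,\E\int wFG_1 .
\end{equation}
Integrating by parts in $\alpha$, we also get
\begin{equation}\label{rec}
G_j=G_j'-(j+2)r^2FG_{j+2},\qquad
G_j':=\frac1{(j+1)!}\Big(\lambda^{j+1}g_0+r\int_0^\lambda\beta^{j+1}k_\alpha\delta_\alpha\,d\alpha\Big).
\end{equation}

The two terms of \eqref{rec} are controlled by the next two lemmas, which are proved in Section \ref{S4}. Set
\[
\bar s=s+\log t,\quad Q=\sqrt{\bar s}\log(t/\bar s)+t^{1/4},\quad R=\sqrt t\,(\sqrt s+\fn)\log^{21}t,\quad \gamma=(1+\lambda)^{-1/10},
\]
and $[G]_U^2=\E\int_U|\wh{wG}|^2m$. Let $\gamma_U=(\int_Um)^{1/2}$ if $U\cap\mathbb A=\emptyset$ and $\lambda\le\log t$. Otherwise let $\gamma_U=\gamma$.

\begin{lemma}\label{lem:div}
We have $\sqrt\eps\,[\delta_\alpha]_U\les(1+\beta/\sqrt\eps)(t\gamma_U+R)$.
\end{lemma}

\begin{lemma}\label{lem:bil}
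For each $\alpha$, the following holds outside an event of probability $O(t^{-100})$. Let $\sqrt t\le\ell\le t$, and let $F_i=\int e^{i\xi\cdot x}c_i\,m\,d\xi$ with $\int|c_i|^2m\le1$ for $i=1,2$. If $\ell<t$, assume that $c_i=0$ on $\{|\xi|\le1/\ell\}$. Then
\[
\Big|\int wF_1F_2\sin\Theta_\alpha\Big|\les(1+\beta/\sqrt\eps)\sqrt\ell\,Q .
\]
\end{lemma}

\begin{proposition}\label{prop:stein}
Under \eqref{range},
\[
\frac{|\E\int wF^UG_1|}{(1\wedge\lambda)^2}\les
\fn\Big(t\gamma_U+o\Big(\frac\Sigma{\sqrt s}\Big)\gamma+\sqrt{ts}\log^{21}t\Big)+o\Big(\frac\Sigma s\Big)\fn^2+\frac1t .
\]
\end{proposition}

\begin{proof}
Write $\lambda_0=(1\wedge\lambda)^2$. Since $k_\alpha\le e^{-c_0\lambda\beta/2}$, for each $j\ge1$ we have
\[
\int_0^\lambda\beta^j(1+\beta/\sqrt\eps)k_\alpha\,d\alpha\les\eps^{(j+1)/2}\lambda_0 .
\]
Apply Lemma \ref{lem:div} to $\delta_\alpha$, and Lemma \ref{lem:odd} with (F3) to $g_0=e^{-r\lambda^2/2}\sin(\lambda ru)$. For $j=1,3$ this gives
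\begin{equation}\label{Gprime}
[G_j']_U\les\eps^{(j+1)/2}\lambda_0\,(t\gamma_U+s^{3/2}\gamma+R).
\end{equation}
We have $|\E\int wF^UG_1'|\les\eps^{-1}\fn\,[G_1']_U$, which is within the claimed bound. By \eqref{rec}, it remains to bound $\E\int wF^UFG_3$.

Events of probability $O(t^{-100})$ contribute $O(\lambda_0t^{-10})$ below. Indeed, the integral in Lemma \ref{lem:bil} is always $O(t)$ by \eqref{table}, and $\eps\|A\|\les1+S_r$. In particular we may assume that $S_r\les\bar s$.

Lemma \ref{lem:bil} with $\ell=t$ gives, by duality and Minkowski's inequality in $\alpha$,
\[
[FG_5]_{\R^2}\les\eps^2\lambda_0(\fn\sqrt t\,Q+t^{-10}).
\]
Hence \eqref{rec} and \eqref{Gprime} yield
\begin{equation}\label{G3}
[G_3]_{\R^2}\les\eps^2\lambda_0\big((t+s^{3/2})\gamma+R+\fn\sqrt t\,Q\big).
\end{equation}

Now put $\vartheta=(\bar s/t)^{1/8}$ and $\ell=\vartheta^2t$. Note that $\vartheta\sqrt t\,Q=o(\Sigma/s)$. Split each of $F^U$ and $F$ into a low part, with frequencies $|\xi|\le1/\ell$, and a high part. By Lemma \ref{lem:bil}, the product of the two high parts contributes $O(\lambda_0\fn^2\vartheta\sqrt t\,Q)$.

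A low part is the Fourier transform of a measure of total variation at most
\[
\iint_{|\theta+\theta'|\le1/\ell}|A(\theta,\theta')|\,dp_1dp_1\les\eps^{-1}\big(\sqrt{\bar s/\ell}+\bar s/\ell\big)\les\eps^{-1}\vartheta^3 .
\]
Here we split $A$ as in (F3). We used Cauchy--Schwarz on the first summand, and Schur's test on each rank-one piece of the second. In a product containing a low part, expand that part in exponentials and apply Cauchy--Schwarz and \eqref{temp} to the other factor. This costs a factor $(t/\ell)^{1/2}=\vartheta^{-1}$. Such products thus contribute $O(\vartheta^2\eps^{-2}\fn\,[G_3]_{\R^2})$, and \eqref{G3} completes the proof.
\end{proof}

\subsection{Reduction to smooth functions}
Call $\varphi$ \emph{regular} if $\varphi(z)=\int_0^\infty c(\lambda)\sin(\lambda z)\,d\lambda$ with $c\in C_c^\infty(0,\infty)$. Put
\[
\Psi(\mu)=e^{\mu^2/2}\,\E\int w\sin(\mu X_1).
\]

\begin{lemma}[Reduction step]\label{lem:red}
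For each $\Lambda$ we have $|\Psi(\mu)|\les_\Lambda\mu^2\Sigma$ on $[0,\Lambda]$. Under Condition \ref{cond}, there are regular $\varphi_n$ with $\E(\varphi-\varphi_n)(N)^2\to0$ and
\[
\lim_{n\to\infty}\limsup_{t\to\infty}\ \sup_f\frac1\Sigma\Big|\E\int w\,(\varphi-\varphi_n)(X_1)\Big|=0 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:odd} and (F3), the term $\E\int wg_0$ in \eqref{main} is $O((1\wedge\lambda)^2\gamma\Sigma)$. For the first assertion, take $\lambda=\mu/r$, apply Proposition \ref{prop:stein} with $U=\R^2$, and average over $r\in[1/3,2/3]$ using \eqref{budget}.

For $\mu\ge1$ take instead $\eps=1/(2\mu^2)$ and $\lambda=\mu/r$. Then \eqref{range} holds with an absolute constant, and \eqref{budget} gives $\int_1^\infty\fn^2\,d\mu/\mu\le s$. Put $\tau=\exp(-t^{1/3})$. Proposition \ref{prop:stein} and Cauchy--Schwarz give, for $\Lambda\ge1$,
\begin{equation}\label{high}
\int_\Lambda^{1/\tau}\Big|\E\int w\sin(\mu X_1)\Big|\frac{d\mu}\mu\les\Lambda^{-1/10}\Sigma+t^{2/3}s\log^{21}t+o(\Sigma).
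\end{equation}
The middle term is also $o(\Sigma)$.

Bounded variation gives $\E|\varphi-P_\tau\varphi|(N)\les\sqrt\tau$. Apply Lemma \ref{lem:BL} with $\varpi$ a small multiple of $\omega/t$, as \eqref{frame} allows, and with $g$ a small multiple of $t^{1/3}|\varphi-P_\tau\varphi|$. We get
\[
\E\int\omega\,|\varphi-P_\tau\varphi|(X_1)\les t^{2/3}s=o(\Sigma).
\]
Finally,
\[
P_\tau\varphi(z)=\int_0^\infty c(\mu)e^{-\tau\mu^2/2}\sin(\mu z)\,d\mu,\qquad c(\mu)=\frac1{\pi\mu}\int\cos(\mu z)\,d\varphi(z)=O(1/\mu),
\]
and the range $\mu>1/\tau$ is negligible. Cutting off and mollifying $c(\mu)e^{-\mu^2/n}$ produces $c_n\in C_c^\infty(0,\infty)$ with $|c_n|\les1/\mu$ and $c_n\to c$ pointwise, such that the associated $\varphi_n$ converge to $\varphi$ in Gaussian $L^2$. Use the first assertion on $[0,\Lambda]$ and \eqref{high} beyond $\Lambda$. Then let $t$, $n$ and $\Lambda$ tend to infinity in this order.
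\end{proof}

The constants $a_3$ and $\sigma$ of $\varphi_n$ converge to those of $\varphi$.

\subsection{The upper bound}

\begin{proposition}\label{prop:up}
Assume Condition \ref{cond}. For every $\eta\in(0,1/2)$ there is $r_0\in(0,\eta)$ such that, for large $t$ and all admissible $f$,
\[
\E\cY(X_1)\le\E\Big[a_3T(u_{r_0})+\sigma t\sqrt{2S_{r_0}-(1-r_0)\|u_{r_0}\|^2}\Big]+\eta\Sigma .
\]
\end{proposition}

\begin{proof}
Both terms in the expectation on the right are $O(\Sigma)$ in $L^1$, uniformly in $r_0\le1/2$. By Lemma \ref{lem:red} we may therefore assume that $\varphi$ is regular. Fix $r_0$.

\smallskip\noindent
$\bullet$ {\bf Step 1.} Define
\[
\Psi_r(\lambda)=-\frac{r^3\lambda^3}6\E T(u_r)-r^2\int_0^\lambda(\lambda-\alpha)e^{r\alpha^2/2}\,\E\int wF\sin(\alpha W_r)\,d\alpha .
\]
We claim that, uniformly for $r\in[r_0,1-r_0]$ and bounded $\lambda$,
\begin{equation}\label{sharp}
|\Psi(r\lambda)-\Psi_r(\lambda)|\le o(\Sigma)(1+\fn_r^2/s).
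\end{equation}
Multiply \eqref{main} by $e^{r\lambda^2/2}$. Its left side becomes $\Psi(r\lambda)$. By Lemma \ref{lem:odd}, its first term on the right becomes the first term of $\Psi_r$, up to $O(s^2)$. It remains to replace $\Theta_\alpha$ by $\alpha W_r$ in $G_1$.

Let $U$ be a small symmetric neighbourhood of $\{0\}\cup\{|\xi|=2\}$. Off $U$ the density $p_2$ is bounded, so $\|F-F^U\|_\omega\les_U\|A\|$. For this part, the replacement costs $O_U(\fn_r\sqrt{ts})$ by \eqref{frame} and \eqref{budget}. For $F^U$ we bound the two expressions separately, by Proposition \ref{prop:stein} and by \eqref{nq}. Each is $O(\fn_rt\gamma_U)+o(\Sigma)(1+\fn_r^2/s)$. Shrinking $U$ proves \eqref{sharp}.

\smallskip\noindent
$\bullet$ {\bf Step 2.} With $c_1=ce^{-\lambda^2/2}$ we have $\E\cY(X_1)=\int c_1\Psi$ and $6a_3=-\int\lambda^3c_1$. Taylor's formula gives
\[
\Psi(\lambda)=\Psi(r_0\lambda)+\frac{1-r_0}{r_0}\lambda\,\partial_\lambda[\Psi(r_0\lambda)]+\int_{r_0}^1\frac{1-r}{r^2}\lambda^2\,\partial_\lambda^2[\Psi(r\lambda)]\,dr .
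\]
Integrate against $c_1$ and move the derivatives off $\Psi$. By Lemma \ref{lem:red}, the first two terms and the range $r>1-r_0$ contribute $O(r_0\Sigma)$, with a constant independent of $r_0$.

On the remaining range, replace $\Psi(r\lambda)$ by $\Psi_r(\lambda)$, using \eqref{sharp} and \eqref{budget}. Moving the derivatives back gives
\[
\E\cY(X_1)=\int_{r_0}^{1-r_0}(1-r)\Big(6ra_3\E T(u_r)+\E\big\langle A_r,\nabla^2\cY_r(W_r)\big\rangle\Big)dr+O(r_0\Sigma)+o(\Sigma).
\]

\smallskip\noindent
$\bullet$ {\bf Step 3.} By \eqref{bridge}, $u_r-u_{r_0}$ is a bounded linear combination of copies of $B$ and of their conditional expectations. Lemma \ref{lem:cubic}(iii) and Jensen's inequality give $\E\|M(u_r-u_{r_0})\|_\op^8\les t^5$. Since $t^{5/8}s=o(\Sigma)$, it follows that $\E T(u_r)=\E T(u_{r_0})+o(\Sigma)$. As $\int_0^16r(1-r)\,dr=1$, this accounts for the term $a_3T(u_{r_0})$.

For the other term, two applications of It\^o's isometry give
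\[
\E\Big[\int_{r_0}^1(1-r)\|\nabla^2\cY_r(W_r)\|^2dr\,\Big|\,\cF_{r_0}\Big]\le\Var(\cY(W_1)\,|\,\cF_{r_0}).
\]
Let $\cY'$ be obtained from $\cY(W_1)$ by resampling the increment $W_{r_0}$. It is independent of $\cF_{r_0}$, and by \eqref{nq},
\[
\E(\cY(W_1)-\cY')^2=2\sum_q(1-(1-r_0)^q)\,q!a_q^2\,n_q(0)\les r_0t^2 .
\]
So the conditional standard deviation of $\cY(W_1)$ is at most $(\sigma+o(1))t$, plus an error that is $O(\sqrt{r_0}\,t)$ in $L^2$. The conditional Cauchy--Schwarz inequality and (F2) now give the claim with error $O(\sqrt{r_0}\,\Sigma)+o(\Sigma)$. It remains to choose $r_0$ small.
\end{proof}

Define
\[
\Phi_t(s)=\max\{\kappa\sqrt t\,a^3+\sigma tb:\ a,b\ge0,\ a^2+b^2=2s\}.
\]
Then $\Phi_t$ is the inverse of $I_t$, and $\Phi_t(s)\asymp\Sigma$. For $v\ge1$,
\begin{equation}\label{Phi}
v^{1/2}\Phi_t(s)\le\Phi_t(vs)\le v^{3/2}\Phi_t(s).
\end{equation}
By Lemma \ref{lem:cubic}, the bracket in Proposition \ref{prop:up} is at most $(1+O(r_0)+o(1))\Phi_t(S_{r_0})$. With (F1), this gives $\E\cY(X_1)\le\Phi_t(s)+o(\Sigma)$ for all admissible $f$. Consequently, for every $\eta>0$ and large $t$,
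\begin{equation}\label{UB}
\PP\big(\cY(B)\ge\Phi_t(s)+\eta\Sigma\big)\le2e^{-s}.
\end{equation}
Otherwise, conditioning on this event would give a contradiction.

\subsection{The lower bound}
For regular $\varphi$ with $a_3\neq0$, put $\zeta=(\sigma t)^{-1}\int_0^1\nabla\cY_r(W_r)\,dr\in\fH$. Let $\sD$ be the Malliavin derivative on the path space of $W$, and identify $e_x$ with $e_x\otimes\mathbf 1_{[0,1]}$. The following lemma is proved in Section \ref{S4}.

\begin{lemma}\label{lem:zeta}
{\rm(i)} $\langle\nabla\cY(W_1),\zeta\rangle/(\sigma t)\to1$ in probability.

{\rm(ii)} Uniformly in $x$, $\theta$ and unit $h\in\fH$, the variables
\[
\sqrt t\,\zeta(x),\qquad\sqrt t\,\|\sD\zeta(x)\|,\qquad\tilde\zeta(\theta),\qquad t^{-1/2}\langle\nabla\cY(W_1),h\rangle
\]
are $O(\sqrt{\log t})$ in $L^4(\PP)$.

{\rm(iii)} The field $F_0(x)=\langle\sD\zeta(x),e_x\rangle$ satisfies $\E\|F_0\|_\omega^2\les t^{1/10}$.
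\end{lemma}

\begin{proposition}\label{prop:low}
Under Condition \ref{cond}, for every $\eta>0$,
\[
\PP\big(\cY(B)\ge\Phi_t(s)-\eta\Sigma\big)\ge e^{-s(1+o(1))}.
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:red} at speed $2s$ and condition as for \eqref{UB}. For $n$ large and then $t$ large, we get
\[
\PP\Big(\Big|\int w(\varphi-\varphi_n)(B)\Big|\ge\eta\Sigma\Big)\le4e^{-2s}.
\]
So we may assume that $\varphi$ is regular.

If $s\le t^{2/3}$, let $(a,b)$ attain $\Phi_t(s)$. Otherwise take $(a,b)=(\sqrt{2s},0)$, which attains it up to $o(\Sigma)$. With $h_0$ from Lemma \ref{lem:cubic}(i), put
\[
h=ah_0+b\zeta .
\]
This is the time integral of an adapted drift. We have $\E\nabla\cY_r(W_r)=0$ and $\E\int_0^1\|\nabla\cY_r(W_r)\|^2dr=\Var\cY(B)$. Hence the law of $W_1+h$ has relative entropy at most $s(1+o(1))$.

Let $\mathcal R(z,v)=\varphi(z+v)-\varphi(z)-\varphi'(z)v$. By Lemma \ref{lem:zeta}, in probability,
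\[
\cY(W_1+h)=\sigma tb+\int w\,\mathcal R(W_1,h)+o(\Sigma).
\]
Since $\varphi$ is odd, $\E\mathcal R(N,v)=a_3v^3+O(v^4)$. Let $g$ be the bounded solution of Stein's equation $zg-\partial_zg=\mathcal R-\E\mathcal R(N,v)$. The standard bounds \cite[Chapter 3]{NP} give $|g|+|\partial_zg|\les v^2$ and $|\partial_vg|\les|v|$. With $\sD^*$ denoting the Skorokhod integral,
\[
\int w\,\mathcal R(W_1,h)=a_3T(h)+O\Big(\int\omega h^4\Big)+\sD^*\int w\,g(W_1,h)\,e_x\,dx+b\int wF_0\,\partial_vg(W_1,h).
\]
We bound the last three terms by Lemma \ref{lem:zeta}. The first has mean $O(a^4+b^4\log^2t)$. By \eqref{frame}, the second has variance
\[
\les t\int\omega\,\E\big(g^2+\|\sD g\|^2\big)\les ts^2\log^2t .
\]
The third is $O(t^{11/20}s)$ in $L^1$. All three are therefore $o(\Sigma)$.

Lemmas \ref{lem:cubic}(iii) and \ref{lem:zeta}(ii) give $T(h)=a^3T(h_0)+o(\Sigma)$ in probability. Thus $\cY(W_1+h)\ge\Phi_t(s)-C\eta\Sigma$ with probability tending to one. We conclude by the entropy inequality: a law $\nu$ of relative entropy $H$ satisfies $-\log\PP(E)\le(H+\log2)/\nu(E)$ for every event $E$.
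\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm1}]
The condition $t\ll y\ll t^2$ means that $1\ll I_t(y)\ll t$. Fix a small $v>0$. Apply \eqref{UB} with $s=(1-v)I_t(y)$ and Proposition \ref{prop:low} with $s=(1+v)I_t(y)$. By \eqref{Phi}, this proves $-\log\PP(Y_t\ge y)\sim I_t(y)$.

Put $y=zt^{5/4}$ and $a=xt^{1/4}$ in \eqref{It}. The point $x=0$ is a minimizer if and only if $\sigma^2+\kappa^2x^4\ge2\kappa zx$ for all $x\ge0$, which is equivalent to $z\le z_c$. As $z\to\infty$, the minimum is asymptotic to $\frac12(z/\kappa)^{2/3}\sqrt t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $s=1-\log\PP(Y_t\ge y)$, so that $\Phi_t(s)\sim y$. Take an admissible $f$ within $t^{-3}$ of the conditional law in total variation. Apply Proposition \ref{prop:up} with a small parameter $\eta_1$. The bracket has mean at least $(1-C\eta_1)\Phi_t(s)$. It is at most $(1+C\eta_1)\Phi_t(s)$, up to an error that is $o(\Sigma)$ in $L^1$. By Markov's inequality, it exceeds $(1-\sqrt{\eta_1})\Phi_t(s)$ with probability $1-O(\sqrt{\eta_1})$.

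For $z>z_c$ the minimizer $a^*$ is positive and unique. Indeed, $x(z-\kappa x^3)$ is concave, so the function in \eqref{It} has at most one positive local minimum. Rescale $a$ by $\sqrt s$ and pass to subsequences on which $z$ converges in $(z_c,\infty]$. We find that $a^*\asymp\sqrt s$, and that near-maximizers of $\Phi_t(s)$ have $a/a^*$ close to one. For small $\eta_1$, it follows that with probability close to one,
\[
\big|\|u_{r_0}\|/a^*-1\big|\le\eta',\qquad a_3T(u_{r_0})\ge(\kappa-\eta')\sqrt t\,\|u_{r_0}\|^3 ,
\]
where $\eta'$ is as small as we wish. By Lemma \ref{lem:cubic}(ii), the conclusion of the theorem holds with $u_{r_0}$ in place of $B$.

Let $\mathcal N(g)=\sup_\theta|\int_D\psi(x)e^{-it\theta\cdot x}g(tx)\,dx|$. For $g=B$ and fixed $\theta$, the integral has variance $O(1/t)$ by \eqref{frame}. A net of mesh $t^{-2}$ gives $\E\mathcal N(B)\les\sqrt{\log t/t}$. By \eqref{bridge} and Jensen's inequality, the same bound holds for $\E\mathcal N(X_1-u_{r_0})$. Since $\rho\gtrsim t^{-1/4}$, we may replace $u_{r_0}$ by $X_1$.
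\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\varphi=\sgn$ we have $a_3=-\frac16\sqrt{2/\pi}$, so $\kappa^2=K_D^2/(27\pi)$. If the statement failed, it would fail along sequences $v_n\to0$ and $t_n$ with $v_nt_n^{3/4}\to\infty$. This contradicts Theorem \ref{thm1} with $y=v_nt_n^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $s=Ky^2/t^3$ for a fixed $K$, so that $1\ll s\ll t$. The quadratic form $\int wH_2(B)$ has variance $2n_2(0)\asymp t^3$ and operator norm $O(t)$. By diagonalization and the G\"artner--Ellis theorem, its tails are Gaussian in the stated range. All other chaoses have $n_q(0)\les t^2\log t$. It therefore suffices to show that $\varphi-a_0-a_2H_2$ contributes $o(t^{3/2}\sqrt s)$ to $\E\cY(X_1)$.

Let $v$ be the Gaussian $L^2$ norm of $\varphi-P_\tau\varphi$, which tends to zero with $\tau$. By Lemma \ref{lem:BL}, the centered version of this bounded function contributes $O(vt^{3/2}\sqrt s+ts)$. The same holds for its second chaos, by \eqref{frame} and \eqref{budget}.

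What remains is $P_\tau\varphi$ without its chaoses of orders $0$ and $2$. It has bounded second derivative, and the gradient of its integral at $W_1$ is $O(t\sqrt{\log t})$ in $L^2$. By Taylor's formula and \eqref{budget}, it contributes $O_\tau(t\sqrt{s\log t}+ts)$.
\end{proof}

\section{Technical results}\label{S4}

\begin{proof}[Proof of Lemma \ref{lem:odd}]
Let $\partial h$ be the spatial gradient. Let $l_1(x)\ge l_2(x)$ be the eigenvalues of the matrix
\[
\int(1+|z|)^{-3}\,\partial h(x+z)\otimes\partial h(x+z)\,dz .
\]
Their product is a weighted integral of $(\partial h(x+z)\wedge\partial h(x+z'))^2$ over $z,z'$. This bilinear expression has a symbol of modulus $|\theta\wedge\theta'|$. That is also the Jacobian of the two-to-one map $(\theta,\theta')\mapsto\theta+\theta'$. Plancherel's theorem therefore gives
\begin{equation}\label{null}
\int_{\R^2}l_1l_2\,dx\les\|h\|^4 .
\end{equation}

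Fix $x$, let $v=h(x+\cdot)$, and use coordinates that diagonalize the matrix. The derivatives of $v$ solve the Helmholtz equation. Interior estimates and $v=-\Delta v$ give
\[
|v|+|\partial v|\les(1+|z|)^{3/2}\sqrt{l_1},\qquad|\partial_2v|+|\partial_2^2v|\les(1+|z|)^{3/2}\sqrt{l_2}.
\]
Let $v_0(z)=v(0)\cos z_1+\partial_1v(0)\sin z_1$. Solve $\partial_1^2v+v=-\partial_2^2v$ along $z_2=0$, and then integrate in $z_2$. This gives $|v-v_0|\les(1+|z|)^3\sqrt{l_2}$.

Let $G$ be smooth and odd. Then $G(v_0)$ has its frequencies at the odd multiples of $(1,0)$, and $G'(v_0)$ at the even ones. Since $v-v_0$ has its frequencies on the unit circle, $G(v_0)+G'(v_0)(v-v_0)$ has none in the open unit disc. Let $\chi_1$ be a Schwartz function with Fourier support in that disc. Taylor's formula gives
\[
|\chi_1*G(h)|\les l_1^{j/2}\,l_2\qquad\text{whenever }|G''(z)|\les|z|^j .
\]

For $G(z)=z^3$ or $\sin z$, take $j=1$. Since $\sqrt{l_1}\,l_2\le(l_1l_2)^{3/4}$, \eqref{null} gives $\|\chi_1*G(h)\|_{4/3}\les\|h\|^3$. For $G(z)=\sin z-z+z^3/6$, take $j=2$, which gives $\|\chi_1*G(h)\|_1\les\|h\|^4$. As $\int wG(h)=\int_{tD}\chi*G(h)$, the first three assertions follow.

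Next let $\chi_2$ be a Schwartz function with Fourier support in $\{1<|\xi|<3\}$, and let $G(z)=\sin z-z$. Then $\chi_2$ annihilates $h$ and $G(v_0)$, and $|G'(z)|\le|z|$. Thus $|\chi_2*\sin h|\les\sqrt{l_1l_2}$, and $\|\chi_2*\sin h\|_2\les\|h\|^2$.

We now split $\|\sin h\|_*^2$ into three regions. On $\{|\xi|\le1/4\}$ we may replace $\sin h$ by $\chi_1*\sin h$ for a suitable $\chi_1$, and the Hardy--Littlewood--Sobolev inequality gives $O(\|h\|^6)$. On $\{||\xi|-2|\le1/4\}$ we may replace it by $\chi_2*\sin h$, and \eqref{table} gives $O(\sqrt t\,\|h\|^4)$. Elsewhere $m$ is bounded, and we get $O(t\|h\|^2)$. The second bound is the geometric mean of the other two.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cubic}]
Take a real $V$ with $\wh V\in C_c^\infty$ and $\|V-\mathbf 1_D\|_4\le\eta_1$, where $\eta_1$ is small. Put $T_V(h)=\int V(x/t)h^3dx$. By Lemma \ref{lem:odd}, for large $t$,
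\begin{equation}\label{TV}
|T(h)-T_V(h)|\les\eta_1\sqrt t\,\|h\|^3,\qquad|T_V(h)|\les\sqrt t\,\|h\|^3 .
\end{equation}
The trilinear kernel of $T_V$ is $t^2\wh V(-t(\theta+\theta'+\theta''))$. It vanishes unless the three directions are within $O_V(1/t)$ of a triad. Their angles then agree modulo $\pi/3$ up to $O_V(1/t)$.

Cut $\R/\frac\pi3\mathbb Z$ into intervals of length about $K/t$, with $K$ large. Delete an $O_V(1/t)$-neighbourhood of their endpoints. After averaging over rotations of the partition, we may assume that the deleted part of $h$ has norm at most $\eta_1\|h\|$. The rest is an orthogonal sum $\sum h_j$, where each $\tilde h_j$ lives on six short arcs, and different $h_j$ do not interact. By \eqref{TV} and polarization,
\[
T(h)=\sum_jT_V(h_j)+O(\eta_1\sqrt t\,\|h\|^3).
\]

Let $\pm\theta_1,\pm\theta_2,\pm\theta_3$ be the centres of the arcs of $h_j$, labelled so that the $\theta_k$ form a triad. Replacing each arc by its tangent gives
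\[
h_j(tx)=2\re\sum_kA_k(x\cdot\theta_k^\perp)e^{it\theta_k\cdot x}+O_K\big(|x|\,t^{-3/2}\|h_j\|\big),\qquad\|h_j\|^2=2t\sum_k\|A_k\|_2^2 .
\]
Here $\wh{A_k}$ is a rescaled copy of $\tilde h_j$ near $\theta_k$, so the $A_k$ are band-limited. In the cube, only the frequencies $\pm t(\theta_1+\theta_2+\theta_3)=0$ survive integration against $V$. Hence
\[
T_V(h_j)=12t^2\re\int V\prod_kA_k(x\cdot\theta_k^\perp)\,dx+o(\sqrt t\,\|h_j\|^3).
\]

H\"older's inequality applied to the three pairwise products gives $\|\prod_kA_k(x\cdot\theta_k^\perp)\|_{4/3}\les\prod_k\|A_k\|_2$. So $V$ may be replaced by $\mathbf 1_D$ at a cost $O(\eta_1\sqrt t\,\|h_j\|^3)$. Since $\prod_k\|A_k\|_2\le(6t)^{-3/2}\|h_j\|^3$ and $12\cdot6^{-3/2}=\sqrt{2/3}$, we obtain
\[
a_3T(h)\le\kappa\sqrt t\,\|h\|^2\max_j\|h_j\|+O(\eta_1\sqrt t\,\|h\|^3).
\]
This is the upper bound. The same computation, starting from nearly optimal $A_k$ with equal norms and $\wh{A_k}\in C_c^\infty$, proves (i). Near-equality forces one $h_j$ to carry almost all the norm. It also forces the corresponding $A_k$ to be nearly optimal and to have nearly equal norms. With \eqref{frame}, this proves (ii).

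For (iii), set $M(g)=\int V(x/t)g(x)\,e_x\otimes e_x\,dx$. The first inequality follows from \eqref{TV} and $h^3-h'^3=(h-h')(h^2+hh'+h'^2)$. Cut $\R/\frac\pi3\mathbb Z$ into $O(t)$ intervals of length about $1/t$. Then $M(g)$ has $O_V(1)$ nonzero blocks in each row and column.

From the kernel, a block of $M(h)$ has squared Hilbert--Schmidt norm $O_V(t\int_E|\tilde h|^2dp_1)$ for a set $E$ of measure $O_V(1/t)$. This is $O_V(\sqrt t\,\|\tilde h\|_{L^4}^2)$. A block of $M(B)$ is Gaussian with expected squared norm $O_V(t)$. Summing eighth moments over the $O_V(t)$ blocks gives $O_V(t^5)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:div}]
Write $m_U=m\mathbf 1_U$. Apply \eqref{iso} to the real and imaginary parts of $v=\int we^{-i\xi\cdot x}\cos\Theta_\alpha(x)\,e_x\,dx$, and integrate against $m_U$. Note that $\nabla\Theta_\alpha(x)=\alpha e_x+\beta rAe_x$ and $\eps\alpha^2\les1$. Using \eqref{table} for the term containing $A$, we get
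\[
\eps[\delta_\alpha]_U^2\les\mathcal E(\Theta_\alpha)^2+\eps\beta^2\log t\ \E\int\omega\|Ae_x\|^2dx,
\]
where
\[
\mathcal E(\Theta)^2=\E\int|\wh{w\cos\Theta}|^2\,(m_U*p_1)+\E\int|\wh{w\sin\Theta}|^2\,(m_U*p_2).
\]
By \eqref{frame}, the term containing $A$ is $O(\beta^2\eps^{-1}\fn^2t\log t)$. By \eqref{table} and (F3), replacing $\Theta_\alpha$ by $\alpha X$ changes $\mathcal E$ by $O(\beta\eps^{-1/2}\sqrt{ts\log t})$. It remains to bound $\mathcal E(\alpha X)$.

\smallskip\noindent
$\bullet$ {\bf The case $\alpha\le\log^{20}t$.} By \eqref{table} and \eqref{budget}, replacing $X$ by $W_r$ changes $\mathcal E$ by $O(\alpha\sqrt{ts\log t})=O(R)$. Let $\pi_q$ be the Poisson weights with mean $r\alpha^2$. The Hermite expansions of the cosine and sine give
\[
\mathcal E(\alpha W_r)^2=\sum_{q\text{ even}}\pi_q\int m_Un_{q+1}+\sum_{q\text{ odd}}\pi_q\int m_Un_{q+2}.
\]
Only odd indices occur. By \eqref{nq}, the sum is $O(t^2(1+\alpha)^{-2})$. If $U\cap\mathbb A=\emptyset$, it is also $O(t^2\int_Um)$.

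\smallskip\noindent
$\bullet$ {\bf The case $\alpha>\log^{20}t$.} Let $X'=\partial_1X$ and $\eta=\alpha^{-1/4}$. Put $\phi_1=\eta^2/(\eta^2+X'^2)$ and $\phi_2=X'/(\eta^2+X'^2)$. Then
\[
we^{i\alpha X}=\Big(w\phi_1-\frac{\partial_1(w\phi_2)}{i\alpha}\Big)e^{i\alpha X}+\partial_1\Big(\frac{w\phi_2e^{i\alpha X}}{i\alpha}\Big).
\]
The factor $1+|\xi|^2$ in \eqref{table} absorbs the outer derivative. Therefore
\[
\mathcal E(\alpha X)^2\les\log t\,\Big(\E\|\phi_1\|_\omega^2+\alpha^{-1}\big(t^2+\E\|\partial_1^2X\|_\omega^2\big)\Big).
\]
By \eqref{frame} and \eqref{budget}, $\E\|\partial_1^2X\|^2_\omega\les t^2$. Lemma \ref{lem:BL} with $v_x=\sqrt2\,\partial_1e_x$ gives $\E\|\phi_1\|_\omega^2\les\eta t^2+ts$. Hence
\[
\mathcal E(\alpha X)\les\sqrt{\log t}\,\big(t\alpha^{-1/8}+\sqrt{ts}\big)\les t\alpha^{-1/10}+R .
\]

In both cases we conclude with the inequality $(1+\alpha)^{-1/10}\le(1+\beta)\gamma$.
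\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:bil}]
Let $\chi_0$ be a real Schwartz function with $\wh\chi_0=1$ on $\{|\xi|\le2\}$. Put $\chi_L=L^{-2}\chi_0(\cdot/L)$ for dyadic $L\in[1,t]$. We claim that, outside an event of probability $O(t^{-100})$,
\begin{equation}\label{box}
|\chi_L*(w\sin\Theta_\alpha)(x)|\les(1+\beta/\sqrt\eps)\,\omega(x)\min\{1,\sqrt{\bar s/L}\}\quad\text{for all }x,L .
\end{equation}

Note that $|\chi_L(x-x')w(x')|\les\omega(x)L^{-2}(1+|x-x'|/L)^{-3}$. This gives the bound with $1$ in place of the minimum. By Lemma \ref{lem:schur}, it also shows that replacing $\Theta_\alpha$ by $\alpha X$ costs $O(\omega(x)\beta\|u\|/\sqrt L)$. This is acceptable by (F1) and (F3).

Now apply Lemma \ref{lem:BL} with $\varpi(x')$ a small multiple of $L^{-1}(1+|x-x'|/L)^{-3}$. With Hoeffding's lemma, it shows that $\chi_L*(w\sin\alpha W_r)(x)/\omega(x)$ is sub-Gaussian with variance parameter $O(1/L)$. Take a union bound over $L$ and over a $1/t$-net of $\{|x|\le t^2\}$. Then pass from $W_r$ to $X$ at the cost of a factor $e^s$. The quotient is $O(1)$-Lipschitz in $x$, and it is $O(1/t)$ for $|x|\ge t^2$. This proves \eqref{box}.

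Split $F_i$ into the part $F_{i,0}$ with frequencies $|\xi|>1$ and the parts $F_{i,L}$ with $1/(2L)<|\xi|\le1/L$. For the largest $L$, take the whole disc $\{|\xi|\le1/L\}$ instead. Only scales $L\le\ell$ occur. Lemma \ref{lem:schur} gives $\|F_{i,0}\|_\omega\les t^{1/4}$ and $\|F_{i,L}\|_\omega\les\sqrt L$. Products involving $F_{1,0}$ or $F_{2,0}$ thus contribute $O(t^{1/4}\sqrt\ell)$.

A product of pieces with scales $L'\le L$ has its frequencies in $\{|\xi|\le2/L'\}$. Against it, $w\sin\Theta_\alpha$ may be replaced by its convolution with $\chi_{L'}$. We conclude by \eqref{box} and
\[
\sum_{L'\le L\le\ell}\sqrt{LL'}\min\{1,\sqrt{\bar s/L'}\}\les\sqrt{\ell\bar s}\,\log(t/\bar s).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:zeta}]
(i) By It\^o's isometry, the variable $\langle\nabla\cY(W_1),\int_0^1\nabla\cY_r(W_r)\,dr\rangle$ has mean $\Var\cY(B)$. By \eqref{nq}, each factor has expected squared norm $O(t^2\sum q!a_q^2)$. We may therefore truncate $\varphi$ to finitely many chaoses. By the product formula \cite[Chapter 6]{NP}, it then suffices to show that the nontrivial self-contractions of $\mathcal T_q=\int w\,e_x^{\otimes q}dx$ have norm $o(t^2)$ for odd $q\ge3$.

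We have $\|\mathcal T_q\|\les t$. So it is enough that $\mathcal T_q$ has norm $o(t)$ as a bilinear form on $\fH^{\otimes j}\times\fH^{\otimes(q-j)}$, for $1\le j<q$. The values of this form are $\int wF_1F_2$, where $F_1$ and $F_2$ are Fourier integrals against $p_j$ and $p_{q-j}$. For $q\ge5$, \eqref{table} bounds the norm by $O(\sqrt{t\log t})$. For $q=3$, one factor has its frequencies on the unit circle. The other can then be restricted to $\mathbb A$, where $p_2$ is bounded, and the norm is $O(\sqrt t)$.

(ii) Let $v$ be a bounded function with frequencies on the unit circle, and let $\mathcal I=\int wv\,(P_{1-r}\varphi)'(W_r)$. Only even chaoses occur. The mean vanishes, and $p_2$ is bounded on the spectrum of $wv$. By \eqref{table}, both $(\E|\mathcal I|^2)^{1/2}$ and the almost sure bound on $\|\sD^3\mathcal I\|$ are $O(\sqrt{\log t}\,\|v\|_\omega)$.

Now apply the Gaussian Poincar\'e inequality in $L^4$ three times, using $\|\E\sD^j\mathcal I\|^2\le j!\,\E|\mathcal I|^2$. It gives the same bound for $\mathcal I$ and $\|\sD\mathcal I\|$ in $L^4(\PP)$. The four assertions follow by taking $v=e_x$, $v=e^{-i\theta\cdot(\cdot)}$ and $v=h$.

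(iii) Up to a constant, $F_0(x)=t^{-1}\int e^{i\xi\cdot x}\,\wh{wg}\,p_2\,d\xi$, where $g=\int_0^1r\,(P_{1-r}\varphi)''(W_r)\,dr$ involves only odd chaoses. Apply Lemma \ref{lem:schur} to $\mu=p_2^{1/10}d\xi$, for which $K\les t^{1/10}$. Since $p_2^{19/10}$ is integrable and is bounded on $\mathbb A$, \eqref{nq} gives
\[
\E\|F_0\|_\omega^2\les t^{-2+1/10}\int\E|\wh{wg}|^2p_2^{19/10}\les t^{1/10}.\qedhere
\]
\end{proof}

\end{document}
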